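\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title[A Poisson law in Linnik's microsquare problem]
{A Poisson law and the exact exceptional density in Linnik's microsquare problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sun and Zhao showed that $\sqrt{\log n}$ is the critical size of $z$ for
representing almost all admissible integers as $n=x^2+y^2+z^2$. We determine
the limiting behaviour at this scale, unconditionally. After normalisation by
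the singular series, the values of $z$ that occur form a Poisson process. Hence
the admissible $n$ having no representation with $1\le z\le C\sqrt{\log n}$
have a natural density, given by an explicit formula. This density is
$\exp(-(\kappa+o(1))C/\sqrt{\log C})$ as $C\to\infty$, where
$\kappa=\frac12\sqrt{\pi e^{-\gamma}}$. Above the critical scale we prove an
asymptotic formula for the number of values of $z$, for almost all $n$.
\end{abstract}
\maketitle

\section{Introduction}

Call $n$ \emph{admissible} if $n\equiv1,2,3,5$ or $6\pmod 8$. Let $b$ be the
indicator function of the positive integers that are sums of two squares.
Landau \cite{Landau} proved that
\begin{equation}\label{landau}
 \sum_{m\le x}b(m)\sim\frac{Ax}{\sqrt{\log x}},\qquad
 A=\frac1{\sqrt2}\prod_{p\equiv3\,(4)}(1-p^{-2})^{-1/2}.
\end{equation}
Let $z_{\min}(n)$ be the least $z\ge1$ with $b(n-z^2)=1$, or $\infty$ if there
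is none. Linnik's microsquare problem asks how small $z_{\min}(n)$ is.

\subsection{Previous results}
Wooley \cite{Wooley} proved that $z_{\min}(n)\le(\log n)(\log\log n)^{2+\eps}$
for almost all admissible $n$. The best results we know for almost all $n$ are
those of Sun and Zhao \cite{SZ}.
\begin{itemize}
\item[(SZ1)] If $\Psi(n)\to\infty$, then $z_{\min}(n)<\Psi(n)\sqrt{\log n}$
for almost all admissible $n$.
\item[(SZ2)] For each fixed $C$, a positive proportion of each admissible class
modulo $8$ has $z_{\min}(n)>C\sqrt{\log n}$.
\end{itemize}
These results do not show that the proportion in (SZ2) has a limit. The upper
bound for it tends to $0$ as $C\to\infty$, with no stated rate. The lower bound
obtained in \cite{SZ} has the shape $\exp(-\exp(cC^2))$.

\subsection{New results}
Let $S_p$ be the set of sums of two squares in $\Z_p$. All Haar measures have
total mass $1$. For $\xi\in\widehat\Z=\prod_p\Z_p$ and integers $n\ge1$ put
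\[
 \lambda_p=\frac{\one_{S_p}}{\operatorname{meas}(S_p)},\quad
 \sigma_p(\xi)=\int_{\Z_p}\lambda_p(\xi_p-z^2)\,dz,\quad
 \Sg(\xi)=\prod_p\sigma_p(\xi),\quad
 \Sg^*(n)=\prod_{p\le\log n}\sigma_p(n).
\]
The product $\Sg$ converges almost everywhere. One has $\sigma_2=1$ on the
class $3\bmod 8$ and $\sigma_2=3/2$ on the other admissible classes
(Lemma~\ref{local}).

\begin{theorem}[The exceptional density]\label{density}
Let $a\in\{1,2,3,5,6\}$ and $C>0$. The integers with
$z_{\min}(n)>C\sqrt{\log n}$ have a relative natural density in the class
$a\bmod8$, equal to
\[
 \Delta_a(C)=8\int_{\xi\equiv a\,(8)}e^{-AC\Sg(\xi)}\,d\xi .
\]
As $C\to\infty$, with $\gamma$ denoting Euler's constant,
\begin{equation}\label{tail}
 \log\Delta_a(C)=-\sigma_2(a)\,\kappa\,\frac{C}{\sqrt{\log C}}
 +O\Big(\frac C{\log C}\Big),\qquad
 \kappa=\tfrac12\sqrt{\pi e^{-\gamma}}=0.664\ldots
\end{equation}
\end{theorem}

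Statement (SZ1) follows from $\Delta_a(C)\to0$, and (SZ2) from $\Delta_a(C)>0$.
The formula for $\Delta_a$ is a special case of the next theorem.

\begin{theorem}[Poisson law]\label{poisson}
Let $J_1,\dots,J_r\subset(0,\infty)$ be disjoint bounded intervals, let
$k_1,\dots,k_r\ge0$ be integers, and let $a\bmod q$ be a residue class. The set
of $n\equiv a\pmod q$ such that
\[
 \#\{z\in\Z:\ z/\sqrt{\log n}\in J_i,\ b(n-z^2)=1\}=k_i\qquad(1\le i\le r)
\]
has natural density
\[
 \int_{\xi\equiv a\,(q)}\ \prod_{i=1}^r
 e^{-A|J_i|\Sg(\xi)}\frac{(A|J_i|\Sg(\xi))^{k_i}}{k_i!}\,d\xi .
\]
For a uniformly random admissible $n\le X$, the point set
$\{A\Sg^*(n)z/\sqrt{\log n}:z\ge1,\ b(n-z^2)=1\}$ converges in distribution, as
$X\to\infty$, to the Poisson process of intensity $1$ on $[0,\infty)$. In
particular $A\Sg^*(n)z_{\min}(n)/\sqrt{\log n}$ is asymptotically exponential
with mean $1$.
\end{theorem}

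From now on $X\to\infty$ and $L=\sqrt{\log X}$. The symbols $\E$ and $\PP$ refer
to a uniformly random integer $n\in(X,2X]$. A star on a sum means that the
variables are distinct integers. Theorem~\ref{poisson} rests on an asymptotic
formula for correlations of every order.

\begin{theorem}\label{corr}
Let $J_1,\dots,J_k\subset(0,\infty)$ be bounded intervals and let
$u:\Z\to\mathbb R$ be periodic. Then
\[
 \lim_{X\to\infty}\E\,u(n)\sideset{}{^*}\sum_{z_i\in LJ_i}
 b(n-z_1^2)\cdots b(n-z_k^2)
 =A^k|J_1|\cdots|J_k|\int_{\widehat\Z}u\,\Sg^k .
\]
\end{theorem}

We also turn the existence statement (SZ1) into an asymptotic formula.

\begin{theorem}\label{asymp}
Let $Y=Y(X)\le X^{1/3}$ be an integer with $Y/\sqrt{\log X}\to\infty$. For all
but $o(X)$ admissible $n\in(X,2X]$,
\[
 \#\{1\le z\le Y:\ b(n-z^2)=1\}=(1+o(1))\,A\Sg^*(n)\frac{Y}{\sqrt{\log X}} .
\]
\end{theorem}

In Theorem~\ref{density} the density is taken with $C$ fixed. We claim no
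uniformity in $C$, and no bound valid for every $n$.

\subsection{The method}
Poisson laws for primes \cite{Gallagher} and for sums of two squares
\cite{FKR,Heimrath} in short intervals have been derived from unproved
$k$-tuple conjectures. We use the same method of moments, but we prove the
averaged $k$-tuple formula that it needs, namely Theorem~\ref{corr}.

The numbers $n-z^2$ lie in a window of length $\asymp L^2$. This window
typically contains a set $B$ of only $\asymp L$ sums of two squares. We split
the sum over one variable $z_i$ into three ranges of frequencies. The first
gives the main term, by a theorem of Matom\"aki and Radziwi\l\l\ \cite{MR}. The
second is controlled by a restriction estimate for a sieve majorant, in the
spirit of \cite{GT,MRT}.

The main new step treats the third range, the minor arcs. The relevant dual
function of $B$ is approximately determined by a random sample of about
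$L^{1-\eta}$ points of $B$. Each possible sample determines a set of
$O(L^{1.41})$ points outside which this approximation is small. A sieve of
dimension about $L^{1-\eta/2}$ shows that $B$ almost never has many points in
such a set. The bound is strong enough to be summed over all possible samples.
The idea of a small fingerprint determining a container comes from
\cite{BMS,ST}, and that of sampling a convolution from \cite{CS}. No theorem
from these three papers is used.

\subsection{Notation}
Throughout, $Y$ is an integer with $L\le Y\le X^{1/3}$, and
\begin{gather*}
 H=4Y^2,\qquad N=H/L\ge Y,\qquad R(n)=\sum_{1\le z\le Y}b(n-z^2),\\
 B=B(n)=\{1\le m\le H:\ b(n+m)=1\},\qquad M=\{x\in\Z:\ H/2<x\le H\}.
\end{gather*}
The \emph{critical case} is $Y=\lceil C_0L\rceil$ with $C_0\ge1$ fixed. We will
also fix a small number $\delta_0>0$ and a large factorial $W$. We always take
$X$ large in terms of all fixed parameters, and $o(1)$ terms may depend on all
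of them. Implied constants may depend on $C_0$, on $\eps$, and on the order of
the moment or correlation considered. They do \emph{not} depend on $\delta_0$ or
$W$ unless this is indicated. We write $e(t)=e^{2\pi it}$, we write $v_p$ for
the $p$-adic valuation, and we put
\[
 t_y(h)=\sum_{p\mid h,\ p>y}\frac1p\qquad(h\ne0).
\]
Expanding $e^{ct_y(h)}$ as a sum over squarefree divisors of $h$ gives, for
fixed $c>0$ and $y\ge2$,
\begin{equation}\label{ty}
 \sum_{1\le h\le x}\big(e^{ct_y(h)}-1\big)
 \le x\Big(\prod_{p>y}\Big(1+\frac{e^{c/p}-1}p\Big)-1\Big)\ll_c\frac xy .
\end{equation}
We also have $e^{ct_y(h)}\ll_{c,\eps}|h|^\eps$.

\section{The singular series}

\begin{lemma}\label{local}
Each $\sigma_p$ is continuous and has mean $1$. If $p\equiv1\pmod4$ then
$\sigma_p=1$. If $p\equiv3\pmod4$ then $|\sigma_p-1|\le1/p$, and
$\sigma_p(\xi)=1-(\frac\xi p)/p$ when $p\nmid\xi$. On admissible classes
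$\sigma_2$ has the values stated above. The product $\Sg$ converges almost
everywhere and in $k$th mean for every $k$. It is positive almost everywhere on
admissible classes, and $\int e^{t\Sg}<\infty$ for all $t$.
\end{lemma}

\begin{proof}
The function $\sigma_p$ is the convolution of the bounded function $\lambda_p$
with the probability density of $z^2$. So it is continuous with mean $1$. For
$p\equiv1\pmod 4$ we have $S_p=\Z_p$.

For $p\equiv3\pmod4$, the nonzero elements of $S_p$ are those of even
valuation, and $\lambda_p=(1+1/p)\one_{S_p}$. If $\xi$ is a quadratic
nonresidue, then $\xi-z^2$ is always a unit. If $\xi$ is a nonzero residue,
then $v_p(\xi-z^2)$ is odd with probability
$2\sum_{j\text{ odd}}(1-1/p)p^{-j}=2/(p+1)$. If $p\mid\xi$, then $\xi-z^2$ is a
unit whenever $z$ is. These facts give the claims for such $p$.

The nonzero elements of $S_2$ are the $2^jc$ with $c\equiv1\pmod 4$, and
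$\lambda_2=2\cdot\one_{S_2}$. For odd $z$, the square $z^2$ is uniform on
$1+8\Z_2$. If $\xi\equiv3\pmod8$, then $\xi-z^2\in S_2$ exactly for odd $z$. If
$\xi\equiv1\pmod4$, this holds for all even $z$ and half of the odd $z$. If
$\xi\equiv2\pmod4$, it holds for all odd $z$ and half of the even $z$.

The $\sigma_p$ are independent, so their partial products form a martingale.
For odd $p$ and real $t$, Hoeffding's lemma gives
\begin{equation}\label{hoeff}
 \int e^{t(\sigma_p-1)}\le e^{t^2/(2p^2)} .
\end{equation}
Use this with $t=k$ for odd $p>k$, and the pointwise bounds for the other
primes. The $k$th moments of the partial products are then at most
$(c\log2k)^k$ for an absolute $c$. This proves the convergence and the
finiteness of $\int e^{t\Sg}$. Finally,
$\sum_{p>2}\log\sigma_p=\sum_{p>2}(\sigma_p-1+O(p^{-2}))$ converges almost
everywhere, since the variances are summable. This gives positivity.
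\end{proof}

Let $\lambda^{(W)}(a)$ be the mean of $\prod_{p\mid W}\lambda_p$ on the class
$a\bmod W$, and put
\[
 \Sg_W(a)=\frac1W\sum_{z\bmod W}\lambda^{(W)}(a-z^2).
\]
By Fubini's theorem and independence, $\Sg_W(a)$ is the mean of $\Sg$ on the
class $a\bmod W$. Thus $\Sg_W\to\Sg$ in mean square as $W\to\infty$ through
factorials.

\begin{lemma}\label{trunc}
For every $\eps>0$,
$\displaystyle\lim_{W\to\infty}\limsup_{X\to\infty}
\PP(|\Sg^*(n)-\Sg_W(n)|>\eps)=0$.
\end{lemma}

\begin{proof}
For fixed $y\ge2$, Lemma~\ref{local} gives
\[
 \sum_{y<p\le\log n}\log\sigma_p(n)
 =-\sum_{\substack{y<p\le\log X\\p\equiv3\,(4)}}\frac1p\Big(\frac np\Big)
 +O\big(1/y+t_y(n)\big).
\]
By orthogonality the character sum has mean square $O(1/y)+o(1)$. Also
$\E\, t_y(n)\ll1/y$. The function $F_y=\prod_{p\le y}\sigma_p$ is continuous,
so $\E F_y(n)\to1$ and $\E|F_y(n)-\Sg_W(n)|\to\int|F_y-\Sg_W|$. The last
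integral is small when $y$ and $W$ are large. The lemma follows.
\end{proof}

\begin{proof}[Proof of \eqref{tail}]
Mertens' formula for the class $3\bmod4$ (see \cite{Uchiyama}) reads
\[
 \prod_{p\le C,\ p\equiv3\,(4)}\Big(1-\frac1p\Big)
 =\frac{\kappa}{A\sqrt{\log C}}\Big(1+O\Big(\frac1{\log C}\Big)\Big).
\]
Let $t$ be $AC\sigma_2(a)$ times this product, and let $V=\prod_{p>C}\sigma_p$.
It suffices to show that $\log\Delta_a(C)=-t+O(C/\log C)$.

On the class $a\bmod8$ we have $AC\Sg\ge tV$. Equality holds if $\xi$ is a
nonzero quadratic residue modulo every $p\le C$ with $p\equiv3\pmod4$. That
event has probability at least $3^{-\pi(C)}$ and is independent of $V$. Since
$V$ has mean $1$, Jensen's inequality gives $\Delta_a(C)\ge3^{-\pi(C)}e^{-t}$.

In the other direction,
$V\ge1+\log V\ge1+\sum_{p>C}(\sigma_p-1)-\sum_{p>C}p^{-2}$. So \eqref{hoeff}
gives
\[
 \log\Delta_a(C)\le-t+(t+t^2/2)\sum_{p>C}p^{-2}=-t+O(C/\log C).\qedhere
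\]
\end{proof}

\section{Two sieve estimates}

For a finite set $U\subset\Z$ and a prime $p\equiv3\pmod4$, let $\Omega_p$ be
the event that $v_p(n+h)=1$ for some $h\in U$. It depends only on $n\bmod p^2$.
Its density satisfies $g_U(p)\le|U|(p-1)/p^2$, with equality if the elements of
$U$ are distinct modulo $p$. For a squarefree product $d$ of such primes,
\begin{equation}\label{rem}
 \PP\Big(\bigcap_{p\mid d}\Omega_p\Big)=\prod_{p\mid d}g_U(p)+O(d^2/X).
\end{equation}

Given $2\le y\le L^{10}$, let $\mathcal P_y$ be the set of primes
$p\equiv3\pmod4$ with $y<p\le X^{1/(4\log y)}$. Call $m$ \emph{$y$-good} if
$v_p(m)\ne1$ for all $p\in\mathcal P_y$. Sums of two squares are $y$-good. By
Mertens' formula,
\[
 \rho_y:=\prod_{p\in\mathcal P_y}\Big(1-\frac{p-1}{p^2}\Big)\asymp\frac{\log y}L .
\]

\begin{lemma}\label{fund}
For each $r$ there is $y_r$ with the following property. If
$y_r\le y\le L^{10}$ and $h_1,\dots,h_r$ are distinct integers with
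$|h_i|\le X/2$, then
\[
 \PP(\text{all }n+h_i\text{ are $y$-good})
 =\rho_y^r\exp\Big(O_r\Big(\frac1y+\sum_{i<j}t_y(h_i-h_j)\Big)\Big).
\]
\end{lemma}

\begin{proof}
Let $U=\{h_1,\dots,h_r\}$. We use the fundamental lemma of the sieve
\cite[Lemma 6.3]{IK}. In bounded dimension, it gives upper and lower sieve
weights of level $Q$ for the primes up to $Q^{1/s}$. The weights are bounded by
$1$, and their main terms are $(1+O(e^{-s}))\prod_p(1-g_U(p))$. Take
$Q=X^{1/4}$ and $s=\log y$. By \eqref{rem}, the probability in question is
\[
 (1+O_r(1/y))\prod_{p\in\mathcal P_y}(1-g_U(p))+O(X^{-1/4}).
\]
The product is $\gg_rL^{-r}$, so the last error can be absorbed in the first.
The ratio of $1-g_U(p)$ to $(1-(p-1)/p^2)^r$ is $\exp(O_r(p^{-2}))$ if $p$
divides no $h_i-h_j$ with $i<j$. Otherwise it is $\exp(O_r(1/p))$.
\end{proof}

Taking $y$ fixed, we obtain for every fixed $r\ge1$
\begin{equation}\label{moments}
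 \E R(n+x)^r\ll_r(Y/L)^r\quad(|x|\le H),\qquad \E|B|^r\ll_rN^r,
\end{equation}
and also
\begin{equation}\label{pair}
 \PP(m,m'\in B)\ll L^{-2}Y^\eps\qquad(m\ne m').
\end{equation}
For the first bound in \eqref{moments}, expand the power and note that
$t_y(z^2-z'^2)\le t_y(z-z')+t_y(z+z')$. By Lemma~\ref{fund}, convexity of the
exponential and \eqref{ty}, the tuples with $j$ distinct entries contribute
$O_r((Y/L)^j)$. The bound for $|B|$ is proved in the same way, and \eqref{pair}
is immediate.

The second estimate is much cruder, but it allows very many shifts.

\begin{lemma}\label{many}
In the critical case, every set $U\subset\{1,\dots,H\}$ with
$1\le|U|=\ell\le Y$ satisfies $\PP(U\subset B)\le Y^{-0.44\ell}$.
\end{lemma}

\begin{proof}
Sieve by the primes $p\equiv3\pmod4$ with $H<p\le Z:=\exp(Y^{9/10})$. For these
primes $g_U(p)=\ell(p-1)/p^2$. Hence, uniformly in $U$,
\[
 \nu:=\sum_pg_U(p)=(0.45+o(1))\,\ell\log Y .
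\]
Let $r$ be an even integer in $[10\nu,10\nu+2]$. Let $e_j\le\nu^j/j!$ be the
$j$th elementary symmetric function of the numbers $g_U(p)$. If $U\subset B$,
then no $\Omega_p$ occurs. Bonferroni's inequalities and \eqref{rem} give
\[
 \PP(U\subset B)\le\sum_{j=0}^r(-1)^je_j+O(Z^{3r}/X)
 \le\prod_p(1-g_U(p))+e_{r+1}+O(Z^{3r}/X).
\]
The product is at most $e^{-\nu}$, and $e_{r+1}\le(e/10)^{10\nu}\le e^{-\nu}$.
Since $\log X\asymp Y^2$, we have $Z^{3r}=\exp(O(Y^{1.9}\log Y))=X^{o(1)}$ and
$e^\nu=X^{o(1)}$. So the probability is at most $3e^{-\nu}\le Y^{-0.44\ell}$.
\end{proof}

\section{The main term}

Let $I\subset[1,Y]$ be an interval of integers, and let $K$ be the indicator
function of $\{z^2:z\in I\}$. Put
\[
 H_0=\lfloor\min(Y^{3/2},L^5)\rfloor,\qquad
 w=\frac1{H_0}\one_{\{W,2W,\dots,H_0W\}},\qquad D=K-K*w,
\]
where $*$ is additive convolution. Thus
$\sum_{z\in I}b(n-z^2)=(K*w*b)(n)+(D*b)(n)$. In this section we evaluate the
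first term.

We use the following special case of \cite[Theorem 1.9 and Corollary 1.10]{MR}.
See also \cite{Mangerel} for a mean square form of that theorem.

\begin{theorem}[Matom\"aki--Radziwi\l\l]\label{MRthm}
Let $f$ be a fixed multiplicative function with $|f|\le1$, such that
$|f(p)|=\one_{p\equiv1\,(4)}$ for all but finitely many $p$. Let
$h=h(X)\le X^{1/16}$ satisfy $h/L\to\infty$. Then the following hold for all
but $o(X)$ integers $x\in[X,2X]$.
\begin{itemize}
\item[(i)] If $f$ is real, then
$h^{-1}\sum_{x<m\le x+h}f(m)=X^{-1}\sum_{X<m\le2X}f(m)+o(1/L)$.
\item[(ii)] If
$\min_{|t|\le X}\sum_{p\le X}(|f(p)|-\operatorname{Re}f(p)p^{-it})/p\to\infty$,
then $h^{-1}\sum_{x<m\le x+h}f(m)=o(1/L)$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{main}
We have
$\displaystyle\E\Big|(K*w*b)(n)-\frac{A|I|}L\Sg_W(n)\Big|^2=o(Y^2/L^2)$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of $d\ge1$ with $b(d)=1$ whose prime factors all
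divide $W$. Put $\beta=\sum_{d\in\mathcal A}1/d$. Let $N_d(a)$ be the number of
reduced classes $c\bmod W$ with $c\equiv1\pmod4$ and $dc\equiv a\pmod W$.

Let $\mathcal U$ be the group of units of $\prod_{p\mid W}\Z_p$ that are
$1\bmod4$. Up to a null set, $\prod_{p\mid W}S_p$ is the disjoint union of the
sets $d\,\mathcal U$ with $d\in\mathcal A$. The measure of $d\,\mathcal U$ is
proportional to $1/d$. Therefore
\begin{equation}\label{lamW}
 \lambda^{(W)}(a)=\frac{2W}{\beta\varphi(W)}\sum_{d\in\mathcal A}\frac{N_d(a)}d .
\end{equation}

Let $\chi_0$ be the principal character modulo $W$, and $\chi_4$ the
nonprincipal character modulo $4$. The function $b$ is the Dirichlet
convolution of $\one_{\mathcal A}$ and $b\chi_0$. The Dirichlet inverse of
$\one_{\mathcal A}$ has finite support. So \eqref{landau} gives
$\sum_{m\le x}b(m)\chi_0(m)\sim(A/\beta)x/\sqrt{\log x}$. Also
$b\chi_0\chi_4=b\chi_0$.

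If $\chi\bmod W$ is neither $\chi_0$ nor $\chi_0\chi_4$, then $\chi$ and
$\chi\chi_4$ are both nonprincipal. For a fixed nonprincipal character $\chi'$,
the Vinogradov--Korobov zero-free region gives
\[
 \sum_{\exp((\log X)^{3/4})<p\le X}\chi'(p)p^{-1-it}=O_{\chi'}(1)\qquad(|t|\le X).
\]
Since $\one_{p\equiv1\,(4)}=(1+\chi_4(p))/2$ for odd $p$, the function
$f=b\chi$ satisfies the hypothesis of Theorem~\ref{MRthm}(ii).

Fix $d\in\mathcal A$ and put $h=WH_0/d$. By Theorem~\ref{MRthm} and
orthogonality, for every reduced class $c\bmod W$ with $c\equiv1\pmod4$,
\[
 \sum_{\substack{x<m\le x+h\\m\equiv c\,(W)}}b(m)
 =\Big(\frac{2A}{\beta\varphi(W)}+o(1)\Big)\frac hL
\]
for all but $o(X)$ integers $x\in[X/(2d),2X/d]$. Apply this with
$x=\lfloor(n-WH_0)/d\rfloor$. With probability $1-o(1)$, the integers $n-Wj$ of
the form $dm$ with $(m,W)=1$ contribute
\[
 \frac{2AW}{\beta\varphi(W)}\frac{N_d(n)}d+o(1)
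\]
to $L(w*b)(n)$. Sum over finitely many $d$ and drop the remaining terms, which
are nonnegative. By \eqref{lamW}, for every $\eps>0$,
\[
 \PP\big(L(w*b)(n)<A\lambda^{(W)}(n)-\eps\big)\to0 .
\]
Since $\lambda^{(W)}$ is bounded, the positive part of
$A\lambda^{(W)}(n)-L(w*b)(n)$ has mean $o(1)$. Both terms have mean $A+o(1)$,
by \eqref{landau}. Hence
\[
 \E\big|L(w*b)(n)-A\lambda^{(W)}(n)\big|=o(1).
\]

The same holds uniformly with $n-z^2$ in place of $n$, since $LY^2=o(X)$. Sum
over $z\in I$ and use
$\sum_{z\in I}\lambda^{(W)}(n-z^2)=|I|\Sg_W(n)+O_W(1)$. The difference in the
lemma therefore has first absolute moment $o(Y/L)$. Its fourth moment is
$O_W((Y/L)^4)$, by \eqref{moments} and $0\le K*w*b\le w*R$. H\"older's
inequality completes the proof.
\end{proof}

\section{A restriction estimate}

The kernels $K$, $K*w$ and $D$ are supported in $[1,H/2]$. We identify
$\{1,\dots,H\}$ with $\Z_H=\Z/H\Z$ and regard them as functions on $\Z_H$. For
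each of these kernels $f$ there is no wraparound on $M$:
\begin{equation}\label{nowrap}
 \sum_{m\in B}f(x-m)=(f*b)(n+x)\qquad(x\in M).
\end{equation}
Norms on $\Z_H$ use counting measure, and $\widehat f(j)=\sum_hf(h)e(jh/H)$.
Note that $\|D\|_1\le2Y$, $\|D\|_2^2\le4Y$ and $\|K*w\|_\infty\le Y/H_0$.

\begin{lemma}\label{weyl}
For fixed $s>4$ we have $\sum_j|\widehat K(j)|^s\ll_sY^s$, and hence
$\sum_j|\widehat K(j)|^4\ll Y^{4+\eps}$. The same bounds hold for $\widehat D$.
If the factorial $W$ is large enough in terms of $\delta_0$, then
$\max_j|\widehat D(j)|\le\delta_0Y$.
\end{lemma}

\begin{proof}
Write $j/H=a/q+\beta$ with $(a,q)=1$, $q\le Y$ and $|\beta|\le1/(qY)$. The
standard approximation to quadratic Weyl sums \cite[Theorem 4.1]{Vaughan} gives
\[
 |\widehat K(j)|\ll Yq^{-1/2}(1+Y^2|\beta|)^{-1/2}+Y^{1/2+\eps}.
\]
As $H\asymp Y^2$, we get
$\sum_j|\widehat K(j)|^s\ll Y^s\sum_qq^{1-s/2}+HY^{s/2+s\eps}\ll Y^s$. The fourth
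moment follows by H\"older's inequality. Also
$|\widehat D|=|\widehat K||1-\widehat w|\le2|\widehat K|$.

If $|\widehat K(j)|>\delta_0Y/2$, then $q(1+Y^2|\beta|)\ll\delta_0^{-2}$. In that
case $q\mid W$, and $|1-\widehat w(j)|\ll WH_0|\beta|=o(1)$. This proves the
last claim.
\end{proof}

From now on $W$ is as in this lemma. Put $\delta_*=\max(Y^{-3/10},1/L)$ and
write
\[
 D=D_1+D_2,\qquad \widehat{D_1}=\widehat D\cdot\one_{|\widehat D|>\delta_*Y}.
\]
Both parts are real. Parseval's identity and Lemma~\ref{weyl} with $s=4.1$ give
\begin{equation}\label{D1}
 \|D_1\|_2^2\ll\delta_*^{-2.1}\le Y^{2/3}.
\end{equation}

For a real function $f$ on $\Z_H$, define $\psi_f$ and the random operator
$T_f:\ell^2(\Z_H)\to\ell^2(B)$ by
\[
 \psi_f(h)=\sum_xf(x)f(x+h),\qquad (T_fG)(m)=\sum_xG(x)f(x-m).
\]
The adjoint $T_f^*$ is convolution with $f$. The matrix of $T_fT_f^*$ is
$(\psi_f(m-m'))_{m,m'\in B}$, and $\widehat{\psi_f}=|\widehat f|^2$.

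\begin{lemma}\label{trace}
Let $\delta_*\le\delta\le\delta_0$, and suppose that
\[
 \max_j|\widehat f(j)|\le\delta Y,\qquad
 \sum_j|\widehat f(j)|^4\ll\delta^{-0.1}Y^4,\qquad
 \max_{h\ne0}|\psi_f(h)|\ll\delta^{-2.1}.
\]
Then $\|T_f\|^2\le\|f\|_2^2+\Theta$, where $\Theta\ge0$ and
$\E\Theta^4\ll\delta N^4$.
\end{lemma}

\begin{proof}
Let $\psi=\psi_f\cdot\one_{h\ne0}$, and let $\Lambda$ be the symmetric matrix
$(\psi(m-m'))_{m,m'\in\Z_H}$. Its eigenvalues are
$|\widehat f(j)|^2-\|f\|_2^2$, so they have modulus at most $\delta^2Y^2$. Also
$\|\psi\|_2^2\le H^{-1}\sum_j|\widehat f(j)|^4\ll\delta^{-0.1}H$. Hence
\[
 \tr\Lambda^4\le(\delta^2Y^2)^2H\|\psi\|_2^2\ll\delta^{3.9}H^4 .
\]

Put $y=\delta^{-10}\le L^{10}$ and $\rho=\rho_y$, so that
$Y\ll\rho H\ll N\log(1/\delta)$. Let $B'\supset B$ be the set of $m\in[1,H]$ for
which $n+m$ is $y$-good. Let $\Theta$ be the norm of the principal submatrix of
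$\Lambda$ indexed by $B'$. Then $\|T_fT_f^*\|\le\|f\|_2^2+\Theta$. Bounding
$\Theta^4$ by a trace, with $m_5=m_1$, gives
\[
 \E\Theta^4\le\rho^4\tr\Lambda^4+
 \sum_{m_1,\dots,m_4}\big|\PP(m_1,\dots,m_4\in B')-\rho^4\big|
 \prod_{i=1}^4|\psi(m_i-m_{i+1})| .
\]

By Lemma~\ref{fund}, convexity and \eqref{ty}, the tuples with four distinct
entries contribute $\ll(\rho H)^4y^{-1}\delta^{-8.4}=(\rho H)^4\delta^{1.6}$.

Since $\psi(0)=0$, any other tuple that contributes has $m_1=m_3$ or $m_2=m_4$.
If it has $r$ distinct entries, Lemma~\ref{fund} bounds the factor
$|\PP-\rho^4|$ by $O(\rho^rY^{0.1})$. Note that
$Y^{0.1}/(\rho H)\ll Y^{-0.9}\le\delta^3$. So the tuples with $r=3$ and $r=2$
contribute, respectively,
\begin{align*}
 &\ll\rho^3Y^{0.1}H\|\psi\|_2^4\ll(\rho H)^3Y^{0.1}\delta^{-0.2}
   \ll(\rho H)^4\delta^{2.8},\\
 &\ll\rho^2Y^{0.1}H\|\psi\|_\infty^2\|\psi\|_2^2
   \ll(\rho H)^2Y^{0.1}\delta^{-4.3}\ll(\rho H)^4\delta^{1.7}.
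\end{align*}
In total $\E\Theta^4\ll N^4\delta^{1.6}\log^4(1/\delta)\ll\delta N^4$.
\end{proof}

\begin{lemma}\label{restr}
We have $(\E\|T_{D_1}\|^8)^{1/8}\ll\delta_0^{1/8}N^{1/2}$.
\end{lemma}

\begin{proof}
Write $D_1=\sum_\delta f_\delta$, where $\delta=2^{-i}\delta_0>\delta_*$ with
$i\ge0$. Here $f_\delta$ carries the frequencies with
$\max(\delta/2,\delta_*)Y<|\widehat D|\le\delta Y$. Lemma~\ref{weyl} with $s=4.1$
gives
\[
 \sum_j|\widehat{f_\delta}(j)|^4\ll\delta^{-0.1}Y^4,\qquad
 \|\psi_{f_\delta}\|_\infty\le\|f_\delta\|_2^2\ll\delta^{-2.1}\le\delta N .
\]
So $\E\|T_{f_\delta}\|^8\ll\delta N^4$ by Lemma~\ref{trace}. Now sum over
$\delta$ using Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{asymp}]
Take $I=\{1,\dots,Y\}$. By Lemma~\ref{restr} and \eqref{moments},
\[
 \E\|D_1*\one_B\|_2^2\le\E\,\|T_{D_1}\|^2|B|\ll\delta_0^{1/4}N^2 .
\]
We claim that $\E\|D_2*\one_B\|_2^2=o(N^2)$. If $\delta_*=1/L$, Parseval's
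identity bounds this by $(Y/L)^2\E|B|\ll N^2/L$.

Otherwise $\delta_*=Y^{-3/10}$ and $H_0=\lfloor Y^{3/2}\rfloor$. For $h\ne0$ the
divisor bound gives $\psi_K(h)\ll Y^\eps$, and so
\[
 |\psi_D(h)|\le\psi_K(h)+3Y\|K*w\|_\infty\ll Y^{1/2}.
\]
Also $\psi_{D_2}=\psi_D-\psi_{D_1}$, because $\widehat{D_1}$ and $\widehat{D_2}$
have disjoint supports. By \eqref{D1} and Lemma~\ref{weyl}, we may apply
Lemma~\ref{trace} to $f=D_2$ with $\delta=\delta_*$. This gives
\[
 \E\|D_2*\one_B\|_2^2\le\E(4Y+\Theta)|B|\ll YN+\delta_*^{1/4}N^2 ,
\]
which is $o(N^2)$ because $N/Y=4Y/L\to\infty$. The claim follows.

Shifting $n$ by $x\in M$ changes $\E|(D*b)(n)|^2$ by $O(Y^2H/X)=o(Y^2/L^2)$.
Average over $x\in M$, and use \eqref{nowrap} and $N^2/H=4Y^2/L^2$. We find
that $\E|(D*b)(n)|^2\ll(\delta_0^{1/4}+o(1))Y^2/L^2$. With Lemma~\ref{main} this
yields
\[
 \E\Big|\frac LYR(n)-A\Sg_W(n)\Big|^2\ll\delta_0^{1/4}+o(1).
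\]
Let $X\to\infty$, then $W\to\infty$, then $\delta_0\to0$. By Lemma~\ref{trunc},
$(L/Y)R(n)-A\Sg^*(n)\to0$ in probability. By Lemmas~\ref{local} and
\ref{trunc}, $\Sg^*(n)$ converges in distribution, over admissible $n$, to an
almost surely positive random variable. The theorem follows.
\end{proof}

\section{The minor arcs: sampling and containers}

In this section we are in the critical case. Thus $N\asymp Y\asymp L$ and
$\delta_*=Y^{-3/10}$. Fix $k\ge1$ and a function $u:\Z\to[-1,1]$ of period $q$.
Let $I_1,\dots,I_k\subset[1,Y]$ be intervals of integers. For
$U\subset\{1,\dots,H\}$, for $x,m\in\{1,\dots,H\}$, and for a kernel $f$ on
$\Z_H$, put
\[
 G_U(x)=\one_M(x)\,u(n+x)\sideset{}{^*}\sum_{z_i\in I_i}\
 \prod_{i=1}^k\one_U(x-z_i^2),\qquad
 \Phi_f(U,m)=\sum_xG_{U\setminus\{m\}}(x)f(x-m).
\]
For given $U$, the function $G_U$ depends on $n$ only through $n\bmod q$.

\begin{proposition}\label{key}
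We have $\displaystyle\E\sum_{m\in B}|\Phi_D(B,m)|\ll(\delta_0^{1/8}+o(1))H$.
\end{proposition}

\begin{proof}
Put
\[
 \eta=\frac1{1000k},\qquad \eps=\frac\eta{100k},\qquad
 \theta=Y^{-\eta},\qquad \ell=\lceil Y^{1-\eta/2}\rceil .
\]
Call $U$ \emph{thin} if $\#\{1\le z\le Y:x-z^2\in U\}\le Y^\eps$ for all
$x\in M$. Subsets of thin sets are thin, and $|G_U|\le Y^{k\eps}$ for thin $U$.

Let $\mathcal G$ be the event that $B$ is thin and $|B|\le Y^{1+\eps}$. By
\eqref{moments} and Markov's inequality, $\mathcal G$ fails with probability
$O_r(Y^{-r})$ for every $r$. The sum to be estimated is always $O(HY^{k+1})$.
So we may discard any event of probability $O(Y^{-k-2})$, and in particular we
may work on $\mathcal G$.

\medskip\noindent\emph{Step 1: the part $D_1$.}
The function $G_B-G_{B\setminus\{m\}}$ is supported on the points $m+z^2$ with
$1\le z\le Y$. On $\mathcal G$ it is bounded by $Y^{k\eps}$. So for $m\in B$, by
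Cauchy--Schwarz and \eqref{D1},
\[
 |\Phi_{D_1}(B,m)-(T_{D_1}G_B)(m)|\le Y^{k\eps}\sum_{1\le z\le Y}|D_1(z^2)|
 \ll Y^{5/6+k\eps}.
\]
Summed over $m\in B$, this error is $o(H)$. Next,
\[
 \sum_{m\in B}|(T_{D_1}G_B)(m)|\le|B|^{1/2}\,\|T_{D_1}\|\,\|G_B\|_2 ,
\]
and $\E\|G_B\|_2^2\le\sum_{x\in M}\E R(n+x)^{2k}\ll H$. Apply H\"older's
inequality with exponents $8/3$, $8$, $2$. By \eqref{moments} and
Lemma~\ref{restr},
\begin{equation}\label{step1}
 \E\,\one_{\mathcal G}\sum_{m\in B}|\Phi_{D_1}(B,m)|
 \ll\delta_0^{1/8}NH^{1/2}+o(H)\ll(\delta_0^{1/8}+o(1))H .
\end{equation}

\medskip\noindent\emph{Step 2: a small sample determines the part $D_2$.}
Fix $n$ for which $\mathcal G$ holds. Form $U\subset B$ by keeping each point
independently with probability $\theta$. Fix $m\in B$.

We have $\Phi_{D_2}(B,m)=\sum_\tau c_\tau$, where $c_\tau=u(n+x)D_2(x-m)$. The
sum is over the tuples $\tau=(x,z_1,\dots,z_k)$ with $x\in M$, with distinct
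$z_i\in I_i$, and with
\[
 V_\tau:=\{x-z_1^2,\dots,x-z_k^2\}\subset B\setminus\{m\}.
\]
Likewise $\Phi_{D_2}(U,m)=\sum_\tau c_\tau\one_{V_\tau\subset U}$. Since
$|V_\tau|=k$, the random variable $\theta^{-k}\Phi_{D_2}(U,m)$ has mean
$\Phi_{D_2}(B,m)$.

The events $V_\tau\subset U$ and $V_{\tau'}\subset U$ are independent if
$V_\tau\cap V_{\tau'}=\emptyset$. In all cases their covariance lies in
$[0,\theta^k]$. So the variance of $\theta^{-k}\Phi_{D_2}(U,m)$ is at most
\[
 \theta^{-k}\sum_{t\in B\setminus\{m\}}\Big(\sum_{\tau:\,t\in V_\tau}|c_\tau|\Big)^2
 \le\theta^{-k}Y^{2k\eps}\sum_{t\in B\setminus\{m\}}\Gamma(t-m)^2,
\]
where $\Gamma(h)=\sum_{1\le z\le Y}|D_2(h+z^2)|$. Here we used that
$t\in V_\tau$ forces $x=t+z^2$ for some $z\le Y$, and that each $x$ occurs in at
most $Y^{k\eps}$ tuples. Let $\mathcal V$ be the sum over $m\in B$ of the last
bound.

Pointwise, $|D_2|\le K+K*w+|D_1|$. By Parseval's identity and the fourth moment
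in Lemma~\ref{weyl}, the first two terms contribute $O(Y^{1+\eps})$ to
$\|\Gamma\|_2$. The third contributes at most $Y\|D_1\|_2$. Hence
$\|\Gamma\|_2^2\ll Y^{8/3}$. Now \eqref{pair} gives
\[
 \E\mathcal V\ll\theta^{-k}Y^{(2k+1)\eps}L^{-2}H\|\Gamma\|_2^2\ll Y^{2.7}.
\]

Put
\[
 \mathcal E(U)=\sum_{m\in B}\big|\Phi_{D_2}(B,m)-\theta^{-k}\Phi_{D_2}(U,m)\big| .
\]
By Cauchy--Schwarz, the mean of $\mathcal E(U)$ over the choice of $U$ is at
most $(|B|\mathcal V)^{1/2}$. By Markov's inequality we can therefore fix, for
each $n$ satisfying $\mathcal G$, a set $U_n\subset B$ with $|U_n|\le3\theta|B|$
and $\mathcal E(U_n)\le3(|B|\mathcal V)^{1/2}$. Then $U_n$ is thin, and
\begin{equation}\label{step2}
 |U_n|\le3Y^{1-\eta+\eps},\qquad
 \E\,\one_{\mathcal G}\,\mathcal E(U_n)\ll Y^{(3.7+\eps)/2}=o(H).
\end{equation}

\medskip\noindent\emph{Step 3: containers.}
Let $\mathcal F$ be the set of all pairs $(U,a)$, where $U\subset\{1,\dots,H\}$
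is thin, $|U|\le3Y^{1-\eta+\eps}$, and $a$ is a class modulo $q$. This family
does not depend on $n$, and
\[
 |\mathcal F|\le q(H+1)^{3Y^{1-\eta+\eps}}\le e^{\ell}.
\]
For $(U,a)\in\mathcal F$, form $G_U$ with $n\equiv a\pmod q$ and define
\[
 \mathcal C(U,a)=U\cup\Big\{m\in\Z_H:\
 \theta^{-k}\Big|\sum_xG_U(x)D_2(x-m)\Big|>Y^{1-\eta}\Big\}.
\]
We have $|\widehat{D_2}|\le Y^{0.7}$ and $\|G_U\|_2^2\le HY^{2k\eps}$. So
Parseval's identity gives
\[
 |\mathcal C(U,a)|\le|U|+\frac{\theta^{-2k}Y^{1.4}HY^{2k\eps}}{Y^{2-2\eta}}
 \le Y^{1.41}.
\]
Thus each $\mathcal C(U,a)$ has at most $(eY^{1.41}/\ell)^\ell$ subsets of size
$\ell$. By Lemma~\ref{many}, the probability that
$|B\cap\mathcal C(U,a)|\ge\ell$ for some $(U,a)\in\mathcal F$ is at most
\[
 e^\ell\Big(\frac{eY^{1.41}}\ell\Big)^\ell Y^{-0.44\ell}
 \le\big(e^2Y^{-0.03+\eta/2}\big)^\ell\le e^{-\ell}.
\]
We discard this event as well.

\medskip\noindent\emph{Step 4: conclusion.}
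For the remaining $n$, the set $\mathcal C=\mathcal C(U_n,n\bmod q)$ satisfies
$|B\cap\mathcal C|<\ell$. For $m\in B\cap\mathcal C$ we use the trivial bound
$|\Phi_D(B,m)|\le Y^{k\eps}\|D\|_1\le2Y^{1+k\eps}$. If
$m\in B\setminus\mathcal C$, then $m\notin U_n$, so the definition of
$\mathcal C$ gives $\theta^{-k}|\Phi_{D_2}(U_n,m)|\le Y^{1-\eta}$. Since
$\Phi_D=\Phi_{D_1}+\Phi_{D_2}$, it follows that
\[
 \sum_{m\in B}|\Phi_D(B,m)|\le2\ell Y^{1+k\eps}+|B|Y^{1-\eta}
 +\mathcal E(U_n)+\sum_{m\in B}|\Phi_{D_1}(B,m)| .
\]
The first two terms are $o(H)$. The other two are handled by \eqref{step2} and
\eqref{step1}.
\end{proof}

\section{Proofs of Theorems \ref{density}, \ref{poisson} and \ref{corr}}

\begin{proof}[Proof of Theorem~\ref{corr}]
We use induction on $k$, the case $k=0$ being trivial. Suppose that the theorem
holds for $k$ and all periodic functions. Let $J_1,\dots,J_{k+1}\subset(0,C_0]$,
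and let $u$ have period $q$ and satisfy $|u|\le1$. Put $Y=\lceil C_0L\rceil$,
$I_i=LJ_i\cap\Z$ and $I=I_{k+1}$. Take $W$ divisible by $q$. Let $Q_j(n)$ denote
the starred sum in the theorem formed with $J_1,\dots,J_j$, with $Q_0=1$. By
\eqref{moments}, $\E Q_k(n)^2\ll1$. We claim that
\begin{equation}\label{decouple}
 \E\,u(n)Q_{k+1}(n)=\E\,u(n)Q_k(n)(K*w*b)(n)+O(\delta_0^{1/8})+o(1).
\end{equation}

For $k=0$ this follows on shifting $n$ by multiples of $W$. Let $k\ge1$.
Removing $m$ from $B$ in the definition of $\Phi_K$ is exactly the condition
that $z_{k+1}$ differ from $z_1,\dots,z_k$. Thus
\[
 \sum_{m\in B}\Phi_K(B,m)=\sum_{x\in M}u(n+x)Q_{k+1}(n+x).
\]
For the kernel $K*w$, the removal excludes $k$ values of $m$ for each tuple
$(x,z_1,\dots,z_k)$. Since $\|K*w\|_\infty\ll Y^{-1/2}$, \eqref{nowrap} gives
\[
 \sum_{m\in B}\Phi_{K*w}(B,m)
 =\sum_{x\in M}u(n+x)Q_k(n+x)\big((K*w*b)(n+x)+O(Y^{-1/2})\big).
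\]
Subtract, take expectations, and divide by $|M|=H/2$. Shifting $n$ by $x$
changes each expectation by $O(Y^{k+1}H/X)$. So Proposition~\ref{key} gives
\eqref{decouple}.

By Lemma~\ref{main} and Cauchy--Schwarz, we may replace $(K*w*b)(n)$ in
\eqref{decouple} by $A|J_{k+1}|\Sg_W(n)$. The induction hypothesis, applied to
the periodic function $u\Sg_W$, then gives
\[
 \limsup_{X\to\infty}\Big|\E\,u(n)Q_{k+1}(n)
 -A^{k+1}|J_1|\cdots|J_{k+1}|\int u\,\Sg_W\Sg^k\Big|\ll\delta_0^{1/8}.
\]
The implied constant is independent of $W$ and $\delta_0$. Let $W\to\infty$
through factorials, so that the integral tends to $\int u\,\Sg^{k+1}$. Then let
$\delta_0\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poisson}]
Let $R_i(n)=\sum_{z\in LJ_i}b(n-z^2)$. Apply Theorem~\ref{corr} with repeated
intervals and with $u$ the indicator of $a\bmod q$. Conditionally on
$n\equiv a\pmod q$, all joint factorial moments of $(R_1,\dots,R_r)$ converge.
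The limits are the factorial moments of the following random vector: choose
$\xi$ uniformly in the class $a\bmod q$, and then choose independent Poisson
variables with means $A|J_i|\Sg(\xi)$. By Lemma~\ref{local}, the moment
generating function of this vector is finite everywhere. So its law is
determined by its moments, and $(R_1,\dots,R_r)$ converges to it in
distribution.

For $X<n\le2X$ we have $\sqrt{\log n}=L+O(1/L)$. Replacing $L$ by $\sqrt{\log n}$
can therefore affect only the $O(1)$ integers $z$ within distance $1$ of an
endpoint of some $LJ_i$. For each of them, $b(n-z^2)=1$ with probability
$O(1/L)$. Summing over dyadic intervals now gives the stated natural density.

Let $\Pi_n=\{z/\sqrt{\log n}:z\ge1,\ b(n-z^2)=1\}$, and view $n$ as an element
of $\widehat\Z$. We have shown that $(n,\Pi_n)$ converges in distribution to
$(\xi,\Pi)$, where, given $\xi$, the process $\Pi$ is Poisson of intensity
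$A\Sg(\xi)$. Each $\Sg_W$ is continuous, so Lemma~\ref{trunc} shows that
$(\Sg^*(n),\Pi_n)$ converges in distribution to $(\Sg(\xi),\Pi)$. The same holds
after conditioning on admissibility, and then $\Sg(\xi)>0$ almost surely. By the
continuous mapping theorem, $A\Sg^*(n)\Pi_n$ converges to $A\Sg(\xi)\Pi$, which
is a Poisson process of intensity $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}]
Apply Theorem~\ref{poisson} with $q=8$, $r=1$, $J_1=(0,C]$ and $k_1=0$. The
estimate \eqref{tail} was proved in Section~2.
\end{proof}

\end{document}
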